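\documentclass[reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand\reptitle{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{restate}[2]{\renewcommand\reptitle{#1 \ref{#2}}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{que}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\renewcommand\phi\varphi
\renewcommand\epsilon\varepsilon
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
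\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove that the von Neumann algebra of $\SL(3,\Z)$ is not isomorphic to that of $\PSL(n,\Z)$ for any $n\geq 4$, and does not even contain it. The main step is to show that the noncommutative $L^p$-space of any subgroup of $\SL(3,K)$, over any field $K$, has the completely contractive approximation property for $4/3\leq p\leq 4$. For $\SL(3,\Z)$ this range is optimal.
\end{abstract}

\title[$\SL(3)$ made discrete]{Multipliers on $\SL(3)$ made discrete and the von Neumann algebra of $\SL(3,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement of the results}

Cowling and Haagerup \cite{CH} used weak amenability to tell apart the von Neumann algebras of lattices in $\Sp(1,n)$ for different $n$. Their invariant is infinite for lattices in simple Lie groups of higher rank \cite{Ha}. For Lie groups made discrete it is rarely finite. Knudby \cite{Kn}, extending joint work with Li \cite{KL}, showed that a connected Lie group is weakly amenable as a discrete group exactly when it is locally a direct product of a solvable group and copies of $\SO(3)$, $\SL(2,\R)$ and $\SL(2,\C)$. So a finer invariant is needed from $\SL(3)$ onwards, notably for the following instance of Connes' rigidity conjecture \cite{Co}. We write $L\Gamma$ for the von Neumann algebra of a discrete group $\Gamma$.

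\begin{que}\label{que:connes}
Are the factors $L\PSL(n,\Z)$, $n\geq 3$, pairwise non-isomorphic?
\end{que}

To our knowledge, no two of these factors have been distinguished before. We settle all pairs that involve $\PSL(3,\Z)=\SL(3,\Z)$.

The invariant we use comes from the work of Lafforgue and de la Salle. It is the set of exponents $p$ for which the noncommutative space $L^p(L\Gamma)$ has the operator space approximation property (OAP). This property is implied by the completely bounded and the completely contractive approximation properties (CBAP and CCAP); see Section~\ref{sec:prelim}. The following negative results are known.

\begin{thm}[\cite{LS,LaS}]\label{thm:known}
Let $\Gamma$ be a lattice in $\SL(n,\R)$ and let $1<p<\infty$. The space $L^p(L\Gamma)$ fails the OAP if $n\geq3$ and $p\notin[4/3,4]$, and also if $n\geq 5$ and $p\notin[3/2,3]$.
\end{thm}

What was missing is a positive result for some $p\neq2$. De la Salle raises this problem for $\SL(3,\Z)$ in \cite[Section~2]{S1} and points out its bearing on Question~\ref{que:connes}; see also \cite{S2}. Multiplier theorems of a local nature were proved in \cite{PRS}. The closest work is the recent preprint \cite{CCA} on completely contractive approximation for $\SL(3)$ and its lattices, which lists the CBAP and the OAP of $L^p(L\SL(3,\Z))$ as open \cite[Question~5.5]{CCA}. We obtain the CCAP, for all subgroups of $\SL(3)$ at once.

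\begin{restate}{Theorem}{thm:main}
Let $K$ be a field and let $\Gamma$ be a subgroup of $\SL(3,K)$, with the discrete topology. There is a net of finitely supported functions on $\Gamma$ that converges pointwise to $1$ and consists of completely contractive multipliers of $L^p(N\rtimes\Gamma)$, for every $4/3\leq p\leq4$ and every trace-preserving action of $\Gamma$ on a tracial von Neumann algebra $N$. In particular, $L^p(L\Gamma)$ has the CCAP for $4/3\leq p\leq 4$.
\end{restate}

Together with Theorem~\ref{thm:known}, this determines the invariant for lattices in $\SL(3,\R)$, endpoints included.

\begin{restate}{Corollary}{cor:range}
Let $\Gamma$ be a lattice in $\SL(3,\R)$ and let $1<p<\infty$. For the space $L^p(L\Gamma)$, each of the CCAP, the CBAP and the OAP holds if and only if $4/3\leq p\leq4$.
\end{restate}

Theorems~\ref{thm:known} and~\ref{thm:main} already separate $n=3$ from $n\geq5$. To include $n=4$, we adapt the argument of \cite{LS} in Section~\ref{sec:four}. The outcome is a non-embedding theorem, which also covers crossed products.

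\begin{restate}{Theorem}{thm:embedding}
Let $\Lambda$ be a lattice in $\SL(n,\R)$ or $\PSL(n,\R)$, where $n\geq4$. Let $\Gamma$ be a subgroup of $\SL(3,K)$ for some field $K$, with a trace-preserving action on a hyperfinite tracial von Neumann algebra $N$. Then $L\Lambda$ is not isomorphic to a von Neumann subalgebra, unital or not, of $N\rtimes\Gamma$.
\end{restate}

\begin{restate}{Corollary}{cor:connes}
Let $n\geq4$.
\begin{enumerate}
\item $L\PSL(n,\Z)$ is not isomorphic to $L\SL(3,\Z)$, nor to any amplification of it.
\item $L^\infty(Y)\rtimes\PSL(n,\Z)$ is not isomorphic to $L^\infty(X)\rtimes\SL(3,\Z)$ for any probability measure preserving actions on $X$ and $Y$.
\end{enumerate}
\end{restate}

The proof of Theorem~\ref{thm:main} rests on an explicit family of multipliers. For every $t>0$ and every subgroup $\Gamma$ of $\SL(3,\C)$, we show that
\[
g\longmapsto\Big(\tfrac13\tr(gg^*)\Big)^{-t}
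\]
is a completely contractive multiplier of $L^4(L\Gamma)$. Property (T) prevents these functions from being positive definite for small $t$. In place of a conditionally negative definite function of two variables, we use a symmetric function of three variables that becomes conditionally negative definite when one variable is frozen. The determinant of $3\times3$ matrices is a cubic form, and the logarithm of its polarization is such a function.

Several ingredients have earlier sources. That the polarized determinant is Lorentzian in any two variables goes back to Alexandrov \cite{Al}, and the resulting kernels on hyperbolic space appear in \cite{FH}. Its non-Archimedean analogue occurs in the theory of hives \cite{Ka}. Deriving an $L^4$ estimate from an identity for products is the method of Cotlar \cite{Cot}, brought to group von Neumann algebras by Mei and Ricard \cite{MR}; we combine it with the dissipativity criterion of \cite{LP}. Cutting off multipliers by analytic continuation follows \cite{CaH,CH}, and the passage to arbitrary fields follows \cite{GHW,KL}.

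We do not distinguish $L\PSL(m,\Z)$ from $L\PSL(n,\Z)$ when $m,n\geq4$. By \cite{S2}, the OAP of $L^p(L\SL(2d-1,\Z))$ for some $p\neq2$ would imply a form of the Kakeya conjecture in dimension $d$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Multipliers}
A \emph{tracial} von Neumann algebra is one equipped with a faithful normal tracial state $\tau$. Let a discrete group $\Gamma$ act on such an algebra $N$, preserving the trace, and put $M=N\rtimes\Gamma$. For $N=\C$ this is $L\Gamma$. The space $L^p(M)$, $1\leq p<\infty$, is the completion of $M$ for the norm $\|x\|_p=\tau(|x|^p)^{1/p}$, and we write $\langle x,y\rangle=\tau(xy^*)$.

Let $u_g$, $g\in\Gamma$, be the canonical unitaries. The finite sums
\[
x=\sum_{g}x_g,\qquad x_g\in Nu_g,
\]
form a $*$-algebra $M_0$, dense in $L^p(M)$. Note that $x_g$ includes the unitary $u_g$. The components $x_g$ are mutually orthogonal, and $(x^*)_g=(x_{g^{-1}})^*$. A function $\phi\colon\Gamma\to\C$ acts on $M_0$ by $m_\phi(x)=\sum_g\phi(g)x_g$. We put
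\[
\|\phi\|_\M=\sup\{\|m_\phi(x)\|_4 : x\in M_0,\ \|x\|_4\leq1\},
\]
where the supremum also runs over all trace-preserving actions of $\Gamma$. Let $\M(\Gamma)$ be the space of functions for which this is finite.

The norm is submultiplicative and dominates the uniform norm, and its unit ball is closed under pointwise limits. Hence $\M(\Gamma)$ is a Banach algebra. Extending a function by zero from a subgroup does not increase its norm, since trace-preserving conditional expectations are contractive on $L^4$. If $\phi$ is positive definite and $\phi(e)=1$, then $m_\phi$ is unital, completely positive and trace-preserving, so $\|\phi\|_\M\leq1$. By polarization,
\begin{equation}\label{eq:FS}
\|\phi\|_\M\leq2\|\phi\|_{B(\Gamma)},
\end{equation}
where $B(\Gamma)$ is the Fourier--Stieltjes algebra.

For the natural operator space structure on $L^p(M)$, the completely bounded norm of a map $T$ is the supremum over $k$ of the norms of $\mathrm{id}\otimes T$ on $L^p(M_k(\C)\otimes M)$ \cite[Lemma~1.7]{Pi}. We have
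\begin{equation}\label{eq:interpolation}
\|m_\phi\colon L^p(M)\to L^p(M)\|_{\mathrm{cb}}\leq\|\phi\|_\M\qquad(4/3\leq p\leq4).
\end{equation}
For $p=4$, replace $N$ by $M_k(\C)\otimes N$. For $p=4/3$, note that the adjoint of $m_\phi$ is $m_{\bar\phi}$, and that $\|\bar\phi\|_\M=\|\phi\|_\M$ by passing to the conjugate algebra. The other exponents follow by interpolation.

\subsection{Approximation properties}\label{sec:AP}
An operator space $E$ has the \emph{CBAP} if its identity is a pointwise limit of finite rank maps with uniformly bounded cb norms. It has the \emph{CCAP} if the bound can be taken to be $1$. It has the \emph{OAP} if the identity lies in the closure of the finite rank maps for the stable point-norm topology, that is, for pointwise convergence of $\mathrm{id}\otimes T$ on $\mathcal K(\ell^2)\otimes_{\min}E$. A cb-bounded net that converges pointwise also converges in this topology, so the CBAP implies the OAP. The OAP passes to completely complemented subspaces.

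Let $S_4$ denote the Schatten class. For a function $\phi$ on a group $G$, let $\|\phi\|_S$ be the supremum, over all finite families $(g_i)$ and $(h_j)$ in $G$, of the norm of the matrix $(\phi(g_ih_j))$ as a Schur multiplier of $S_4$. This norm dominates the uniform norm. It does not increase under two-sided translation, averaging, or composition with a homomorphism. We use the following combination of results of Lafforgue and de la Salle.

\begin{thm}[{\cite[Corollary~3.13, Theorems~2.5 and~1.19]{LS}}]\label{thm:LS}
Let $\Lambda$ be a lattice in a second countable locally compact group $G$. If $L^4(L\Lambda)$ has the OAP, then there is a net $(\phi_\alpha)$ in $C_0(G)$ that converges to $1$ uniformly on compact sets and satisfies $\sup_\alpha\|\phi_\alpha\|_S<\infty$.
\end{thm}

Let $X$ and $Y$ be compact boxes in Euclidean space. Suppose that $\phi\colon G\to\C$, $u\colon X\to G$, $v\colon Y\to G$ and $R\colon X\times Y\to\C$ are continuous. Viewing $R$ as an integral operator from $L^2(Y)$ to $L^2(X)$, we have
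\begin{equation}\label{eq:test}
\Big|\iint\phi(u(\xi)v(\eta))R(\xi,\eta)\,d\xi\,d\eta\Big|\leq(|X||Y|)^{1/2}\,\|\phi\|_S\,\|R\|_{S_4}.
\end{equation}
Indeed, when $u$, $v$ and $R$ are step functions on regular grids, this follows from the definition, because the operator norm is at most the $S_4$-norm. The general case follows by uniform approximation.

\section{Multipliers from functions of three variables}\label{sec:tripod}

\begin{defn}\label{def:tripod}
A \emph{tripod function} on a group $\Gamma$ is a function $\ell\colon\Gamma^3\to\R$ with the following properties.
\begin{enumerate}
\item[(a)] $\ell$ is invariant under permutations of the variables and under simultaneous left translation, and $\ell(e,e,e)=0$.
\item[(b)] With $\psi(g)=\ell(e,e,g)$, the kernel $(g,h)\mapsto\psi(g)+\psi(h)-\ell(e,g,h)$ is positive definite.
\end{enumerate}
We call $\psi$ the \emph{length} of $\ell$.
\end{defn}

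For a group acting on a tree, the total length of the tripod spanned by three orbit points is an example. In general $\psi$ need not be symmetric.

By (b) there is a map $c$ from $\Gamma$ to a real Hilbert space such that
\[
\ell(e,g,h)=\psi(g)+\psi(h)-\langle c(g),c(h)\rangle.
\]
By (a) we have $\ell(e,g,g)=\psi(g^{-1})$ and $\ell(e,g^{-1},h)=\ell(e,g,gh)$. These two equalities read
\begin{gather}
\|c(g)\|^2=2\psi(g)-\psi(g^{-1}),\label{eq:norm}\\
\psi(g^{-1})+\psi(h)-\langle c(g^{-1}),c(h)\rangle=\psi(g)+\psi(gh)-\langle c(g),c(gh)\rangle.\label{eq:key}
\end{gather}
In particular, $3\psi(g)=2\|c(g)\|^2+\|c(g^{-1})\|^2\geq0$.

\begin{lem}\label{lem:sector}
Let $\psi$ be the length of a tripod function on $\Gamma$, let $M=N\rtimes\Gamma$ be a tracial crossed product, and put $A=m_\psi$. For $x\in M_0$, the number
\[
E(x)=\tau\big(A(x)\,x^*xx^*\big)
\]
satisfies $|\im E(x)|\leq2\re E(x)$.
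\end{lem}

\begin{proof}
Let $F\subseteq\Gamma$ be a finite symmetric set containing $e$ and the support of $x$. Choose an orthonormal basis $(e_j)$ of the span of $c(FF)$, and let $C_j$ be the multiplier given by the real function $g\mapsto\langle c(g),e_j\rangle$.

For a real function $\phi$ we have $m_\phi(x)^*=\sum_g\phi(g^{-1})(x^*)_g$. Multiply \eqref{eq:key} by $(x^*)_g\,x_h\in Nu_{gh}$ and sum over $g,h\in F$. Term by term, this gives
\begin{equation}\label{eq:cotlar}
A(x)^*x+x^*A(x)-\sum_jC_j(x)^*C_j(x)=A(x^*)x+A(x^*x)-\sum_jC_j\big(C_j(x^*)x\big).
\end{equation}
Consider the following vectors in $\bigoplus_jL^2(M)$:
\begin{align*}
a&=\big(C_j(x)x^*\big)_j,& b&=\big(C_j(xx^*)\big)_j,\\
a'&=\big(C_j(x^*)x\big)_j,& b'&=\big(C_j(x^*x)\big)_j.
\end{align*}
We take the inner product of \eqref{eq:cotlar} with $w=x^*x$. By the trace property, the left-hand side gives $2\re E(x)-\|a\|^2$. On the right-hand side, the first term gives $E(x^*)$. The last sum gives $\langle a',b'\rangle$, because each $C_j$ is symmetric on $L^2$. For the middle term, note that $w=w^*$, so $\|w_g\|_2=\|w_{g^{-1}}\|_2$. Hence \eqref{eq:norm} yields
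\[
\langle A(w),w\rangle=\sum_g\psi(g)\|w_g\|_2^2=\sum_g\big(2\psi(g)-\psi(g^{-1})\big)\|w_g\|_2^2=\|b'\|^2.
\]
This proves the first of the following identities. The second is the first with $x$ replaced by $x^*$.
\begin{align}
2\re E(x)-E(x^*)&=\|a\|^2+\|b'\|^2-\langle a',b'\rangle,\label{eq:first}\\
2\re E(x^*)-E(x)&=\|a'\|^2+\|b\|^2-\langle a,b\rangle.\label{eq:second}
\end{align}
Adding twice the real part of \eqref{eq:first} to the real part of \eqref{eq:second}, we get
\begin{align*}
3\re E(x)&=2\|a\|^2+\|b\|^2-\re\langle a,b\rangle+\|a'-b'\|^2+\|b'\|^2\\
&\geq(2\sqrt2-1)\|a\|\|b\|\geq\tfrac32\|a\|\|b\|.
\end{align*}
The imaginary part of \eqref{eq:second} gives $|\im E(x)|=|\im\langle a,b\rangle|\leq\|a\|\|b\|$.
\end{proof}

\begin{thm}\label{thm:semigroup}
Let $\psi$ be the length of a tripod function on $\Gamma$. Then $\|e^{-z\psi}\|_\M\leq1$ for every $z$ in the sector $\Sigma=\{z\in\C: 2|\im z|\leq\re z\}$.
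\end{thm}

\begin{proof}
Let $x\in M_0$ and put $y(s)=\sum_ge^{-sz\psi(g)}x_g$ for $s\in\R$. This is a smooth curve in a finite-dimensional subspace of $M_0$, and $y'=-zA(y)$. By Lemma~\ref{lem:sector},
\[
\frac{d}{ds}\|y\|_4^4=\frac{d}{ds}\tau(yy^*yy^*)=4\re\tau(y'y^*yy^*)=-4\re\big(zE(y)\big)\leq0.
\]
Thus $\|y(1)\|_4\leq\|x\|_4$.
\end{proof}

\section{Approximation on $\SL(3)$ made discrete}\label{sec:three}

We construct a tripod function for each absolute value of the field. Let $D$ be the \emph{mixed discriminant}, the symmetric trilinear form on the real vector space of Hermitian $3\times3$ matrices determined by $D(P,P,P)=\det P$.

\begin{lem}\label{lem:arch}
The function $\ell(g,h,k)=\log D(gg^*,hh^*,kk^*)$ is a tripod function on $\SL(3,\C)$, with length $\psi(g)=\log\big(\frac13\tr(gg^*)\big)$.
\end{lem}

\begin{proof}
The maps $P\mapsto gPg^*$, $g\in\SL(3,\C)$, preserve the determinant and hence $D$. The quadratic term of $\det(1+P)$ is $3D(1,P,P)=\frac12\big((\tr P)^2-\tr P^2\big)$, so
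\[
D(1,P,Q)=\tfrac16\big(\tr P\tr Q-\tr(PQ)\big).
\]
For positive invertible $P$, put $\beta(P)=\sqrt{3/2}\,\big(P/\tr P-\frac13\big)$. Since $\tr P^2<(\tr P)^2$, this matrix has Hilbert--Schmidt norm less than $1$, and
\[
D(1,P,Q)=\frac{\tr P}{3}\cdot\frac{\tr Q}{3}\cdot\big(1-\langle\beta(P),\beta(Q)\rangle\big)>0.
\]
So $\ell$ is well defined, satisfies (a), and has the stated length. The kernel in (b) is
\[
-\log\big(1-\langle\beta(gg^*),\beta(hh^*)\rangle\big)=\sum_{m\geq1}\frac1m\langle\beta(gg^*),\beta(hh^*)\rangle^m,
\]
which is positive definite by the Schur product theorem.
\end{proof}

\begin{lem}\label{lem:nonarch}
Let $K$ be a field with a non-Archimedean absolute value. Write $g_1,g_2,g_3$ for the columns of a matrix $g$, and $|g|$ for the largest absolute value of its entries. Then
\[
\ell(g,h,k)=\log\max_{i,j,m}|\det(g_i,h_j,k_m)|
\]
is a tripod function on $\SL(3,K)$, with length $\psi(g)=\log|g|$.
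\end{lem}

\begin{proof}
Property (a) and the formula for $\psi$ are immediate. Equip $K^3$ and its exterior powers with the maximum norms. The kernel in (b) is $-\log\delta(g,h)$, where
\[
\delta(g,h)=\frac{\max_{i,j}|g_i\wedge h_j|}{|g||h|}\in(0,1].
\]
Given $u,v,w\in K^3$, choose a coordinate functional $f$ with $|f(v)|=|v|$. Contracting $u\wedge v\wedge w$ with $f$ gives
\[
f(u)\,v\wedge w-f(v)\,u\wedge w+f(w)\,u\wedge v,
\]
and the norm of this element is at most $|u\wedge v\wedge w|\leq|u\wedge v||w|$. Therefore
\[
|v||u\wedge w|\leq\max\big(|u||v\wedge w|,\ |w||u\wedge v|\big).
\]
Take $u=g_i$, $w=h_j$, and let $v$ be a longest column of $k$. We obtain $\delta(g,h)\leq\max(\delta(g,k),\delta(k,h))$. For each $r$, the relation $\delta\leq r$ is thus symmetric and transitive. It is an equivalence relation on a subset of the group, so its indicator function is a positive definite kernel. The same then holds for $-\log\delta=\int_0^1 1_{\{\delta\leq r\}}\,dr/r$.
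\end{proof}

Call an absolute value on $K$ \emph{admissible} if it comes from an embedding $K\to\C$, or if it is non-Archimedean with discrete value group. A set of matrices is \emph{bounded} if the absolute values of their entries are bounded.

\begin{lem}\label{lem:cutoff}
Let $K$ be a field with an admissible absolute value, and let $\Gamma$ be a subgroup of $\SL(3,K)$. For every finite $F\subseteq\Gamma$ and $\epsilon>0$, there is a function $\phi$ on $\Gamma$ with bounded support such that $\|\phi\|_\M\leq1$ and $|\phi-1|\leq\epsilon$ on $F$.
\end{lem}

\begin{proof}
Restrict to $\Gamma$ the tripod function of Lemma~\ref{lem:arch} or~\ref{lem:nonarch}, and let $\psi$ be its length. Let $I\subseteq\M(\Gamma)$ be the norm closure of the multipliers with bounded support. It is a closed ideal. It suffices to prove that $e^{-t\psi}\in I$ for all $t>0$, since we may then approximate $e^{-t\psi}$ for small $t$ and rescale.

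We first show that $e^{-T\psi}\in I$ for some $T>0$. (For $\SL(3,\Z)\subseteq\SL(3,\C)$ this is clear, since $e^{-5\psi}$ is summable.)

In the Archimedean case, put $G=\SL(3,\C)$, regard $e^{-T\psi}$ as a function on $G$, and take $\eta\in C_c^\infty(G)$ with integral $1$. Then
\[
e^{-T\psi}=\int_Gf_h\,dh,\qquad f_h(g)=e^{-T\psi(g)}\eta(h^{-1}g).
\]
With $P=h^*h/\tr(h^*h)$ we have $f_h(hg)=e^{-T\psi(h)}\eta(g)\tr(g^*Pg)^{-T}$. As $P$ runs through the compact set of positive semidefinite matrices of trace $1$, the functions $g\mapsto\eta(g)\tr(g^*Pg)^{-T}$ stay bounded in $C_c^\infty(G)$. They are therefore bounded in the Fourier algebra $A(G)$, which contains $C_c^\infty(G)$ continuously \cite{Ey}. So $\|f_h\|_{A(G)}\leq C_Te^{-T\psi(h)}$. The Haar measure of $\{\psi\leq r\}$ grows at most exponentially in $r$, so this bound is integrable for large $T$. Truncating the integral, we approximate $e^{-T\psi}$ in $A(G)$ by compactly supported functions. Restriction $A(G)\to B(\Gamma)$ is contractive, and \eqref{eq:FS} gives $e^{-T\psi}\in I$.

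In the discrete case, $\psi$ takes values in $\{0,\alpha,2\alpha,\dots\}$ for some $\alpha>0$. Put $T_0=2\pi/\alpha$. Then
\[
1_{\{\psi=k\alpha\}}=e^{T_0k\alpha}\,\frac{\alpha}{2\pi}\int_{-\pi/\alpha}^{\pi/\alpha}e^{isk\alpha}e^{-(T_0+is)\psi}\,ds.
\]
By Theorem~\ref{thm:semigroup}, this function has norm at most $e^{T_0k\alpha}$. Hence for $T>T_0$ the series $e^{-T\psi}=\sum_ke^{-Tk\alpha}1_{\{\psi=k\alpha\}}$ converges in $\M(\Gamma)$, and $e^{-T\psi}\in I$.

In both cases $e^{-t\psi}\in I$ for all $t\geq T$, as $I$ is an ideal. The map $z\mapsto e^{-z\psi}$ is holomorphic from the interior of $\Sigma$ to $\M(\Gamma)$. Indeed, if $\Sigma$ contains the closed disc of radius $r$ about $z_0$, then Cauchy's formula, applied pointwise, and Theorem~\ref{thm:semigroup} show that the $k$th Taylor coefficient at $z_0$ has norm at most $r^{-k}$. The induced map into $\M(\Gamma)/I$ vanishes on $[T,\infty)$, so it vanishes identically.
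\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a field and let $\Gamma$ be a subgroup of $\SL(3,K)$, with the discrete topology. There is a net of finitely supported functions on $\Gamma$ that converges pointwise to $1$ and consists of completely contractive multipliers of $L^p(N\rtimes\Gamma)$, for every $4/3\leq p\leq4$ and every trace-preserving action of $\Gamma$ on a tracial von Neumann algebra $N$. In particular, $L^p(L\Gamma)$ has the CCAP for $4/3\leq p\leq 4$.
\end{thm}

\begin{proof}
Let $F\subseteq\Gamma$ be finite and let $\epsilon>0$. By \eqref{eq:interpolation}, we need a finitely supported $\phi$ with $\|\phi\|_\M\leq1$ and $|\phi-1|\leq\epsilon$ on $F$. If $\Gamma$ is a discrete subgroup of $\SL(3,\C)$, such as $\SL(3,\Z)$, then its bounded subsets are finite and this is Lemma~\ref{lem:cutoff}.

In general, extension by zero allows us to assume that $F$ generates $\Gamma$. The entries of the elements of $\Gamma$ then lie in a finitely generated ring $R$, and we may assume that $K$ is its field of fractions. Guentner, Higson and Weinberger \cite{GHW} proved that finitely generated fields are discretely embeddable. This means that there is a sequence $|\cdot|_1,|\cdot|_2,\dots$ of admissible absolute values on $K$ such that the set
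\[
\{r\in R:|r|_n\leq C_n\text{ for all }n\}
\]
is finite for every sequence of constants $(C_n)$. Let $\phi_n$ be given by Lemma~\ref{lem:cutoff} for $|\cdot|_n$, $F$ and $2^{-n}\epsilon$. Let $\phi$ be a pointwise cluster point of the products $\phi_1\cdots\phi_n$. Then $\|\phi\|_\M\leq1$ and $|\phi-1|\leq\epsilon$ on $F$. The support of $\phi$ is bounded for every $|\cdot|_n$, so it is finite.

The resulting multipliers are complete contractions converging to the identity on $M_0$, and hence on $L^p(N\rtimes\Gamma)$. For $N=\C$ they have finite rank.
\end{proof}

\begin{cor}\label{cor:range}
Let $\Gamma$ be a lattice in $\SL(3,\R)$ and let $1<p<\infty$. For the space $L^p(L\Gamma)$, each of the CCAP, the CBAP and the OAP holds if and only if $4/3\leq p\leq4$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main} gives the CCAP inside this interval, and Theorem~\ref{thm:known} excludes the OAP outside it.
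\end{proof}

\section{Schur multipliers on $\SL(4,\R)$}\label{sec:four}

This section is needed only for the case $n=4$ of our results, since \cite{LaS} covers $n\geq5$. As in \cite{LS}, we test a multiplier against a Radon transform with small Schatten norm and then move out to infinity in the Weyl chamber.

Let $G=\SL(4,\R)$. For $s=(s_1,s_2,s_3)\in\R^3$ put $s_0=s_4=0$ and
\[
a(s)=\operatorname{diag}\big(e^{s_j-s_{j-1}}\big)_{j=1}^4,\qquad d(s)=\min_{1\leq j\leq3}(2s_j-s_{j-1}-s_{j+1}).
\]
For $g\in G$, let $\kappa(g)\in\R^3$ have coordinates $\log\|{\wedge^j}g\|$, $j=1,2,3$. The singular value decomposition says that $g\in\SO(4)\,a(\kappa(g))\SO(4)$. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and fix a smooth probability density $\chi$ with compact support in $(-1,1)$.

\begin{lem}\label{lem:move}
There are constants $C$ and $d_0$ with the following property. Let $\phi$ be a continuous $\SO(4)$-bi-invariant function on $G$ with $\|\phi\|_S\leq1$, and suppose that $f(s)=\phi(a(s))$ is $1$-Lipschitz. If $d(s)\geq d_0$ and $i\in\{1,2,3\}$, then
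\[
\Big|\int f(s+te_i)\chi'(t)\,dt\Big|\leq Ce^{-d(s)/32}.
\]
\end{lem}

\begin{proof}
All implied constants depend only on $\chi$. Let $X=[0,1]^2\times[0,1]$ and $Y=[0,1]^2\times[-5,5]$, with points $(x,z)$ and $(y,z')$. We index the coordinates of $x$ and $y$ by the two elements $k$ of $\{1,2,3,4\}\setminus\{i,i+1\}$. In terms of matrix units, put
\begin{align*}
u(x,z)&=1+zE_{i,i+1}+\sum_{k<i}x_kE_{k,i+1}+\sum_{k>i+1}x_kE_{i,k},\\
v(y,z')&=1+z'E_{i,i+1}+\sum_{k<i}y_kE_{i,k}+\sum_{k>i+1}y_kE_{k,i+1}.
\end{align*}
Then $uv=u+v-1+\big(\sum_{k>i+1}x_ky_k\big)E_{i,i+1}$. This matrix is unitriangular when $i$ is listed first and $i+1$ last, so all its principal minors equal $1$. Let $\sigma\in\SO(4)$ be the rotation by $\pi/2$ in the coordinates $i,i+1$, and let $\Delta_j$ denote the upper left $j\times j$ minor. Right multiplication by $\sigma$ interchanges columns $i$ and $i+1$ up to sign. Hence $|\Delta_j(uv\sigma)|=1$ for $j\neq i$, and $|\Delta_i(uv\sigma)|=|w|$, where
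\[
w=z+z'+B(x,y),\qquad B(x,y)=\sum_{k>i+1}x_ky_k-\sum_{k<i}x_ky_k.
\]

Put $d=d(s)$, $\delta=e^{-d/8}$ and $r=s+\frac d8e_i$, so that $d(r)\geq7d/8$. The diagonal matrix $e^{-r_j/2}{\wedge^j}a(r/2)$ has first entry $1$, and its other entries are at most $e^{-7d/16}$. For $g=a(r/2)\,uv\sigma\,a(r/2)$ it follows that
\[
e^{-r_j}\|{\wedge^j}g\|=|\Delta_j(uv\sigma)|+O(e^{-7d/16}).
\]
If $d$ is large and $\delta/e\leq w\leq e\delta$, we deduce that $\kappa(g)=s+\log(w/\delta)e_i+O(e^{-5d/16})$, and so
\begin{equation}\label{eq:cartan}
\phi(g)=f\big(s+\log(w/\delta)e_i\big)+O(e^{-5d/16}).
\end{equation}

Define $\rho(t)=\chi'(\log t)/t$ for $t>0$, and $\rho(t)=0$ otherwise. This function is smooth, is supported in $[1/e,e]$, and has integral zero. Consider the kernel $R=\delta^{-1}\rho(w/\delta)$ on $X\times Y$. For fixed $x,z,y$, the range of $w$ contains $[0,e]$. Integrating first in $z'$ and using \eqref{eq:cartan}, we get
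\[
\iint\phi(g)R=\int f(s+te_i)\chi'(t)\,dt+O(e^{-5d/16}).
\]
By \eqref{eq:test}, the left-hand side is $O(\|R\|_{S_4})$.

It remains to estimate this norm. Clearly $\|R\|_{S_2}^2=O(\delta^{-1})$. For the operator norm, let $z$ and $z'$ range over $\R$ and take the Fourier transform in these variables. At frequency $\lambda$ we obtain the kernel $\hat\rho(\delta\lambda)e^{i\lambda B(x,y)}$. By Plancherel's theorem in $\R^2$, its operator norm is at most $2\pi|\hat\rho(\delta\lambda)|/|\lambda|$, which is $O(\delta)$ because $\hat\rho(0)=0$. Thus $\|R\|_{S_4}^4\leq\|R\|^2\|R\|_{S_2}^2=O(\delta)$, and $\delta^{1/4}=e^{-d/32}$.
\end{proof}

\begin{prop}\label{prop:four}
If $\Lambda$ is a lattice in $\SL(n,\R)$ or $\PSL(n,\R)$ with $n\geq4$, then $L^4(L\Lambda)$ does not have the OAP.
\end{prop}

\begin{proof}
Suppose that it does. Pull back the net of Theorem~\ref{thm:LS} to $G=\SL(4,\R)$ along the upper left corner map, which is a proper homomorphism. Convolve it on both sides with a smooth, compactly supported, $\SO(4)$-bi-invariant probability density $\eta$. We obtain bi-invariant functions $\phi_\alpha\in C_0(G)$ that converge to $1$ uniformly on compact sets and satisfy $\sup_\alpha\|\phi_\alpha\|_S<\infty$. The functions $f_\alpha(s)=\phi_\alpha(a(s))$ are uniformly Lipschitz, since $\|\eta(a(s)\,\cdot)-\eta\|_1=O(|s|)$.

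Put $F_\alpha(s)=\int f_\alpha(s+t)\chi(t_1)\chi(t_2)\chi(t_3)\,dt$. Lemma~\ref{lem:move}, applied to a fixed multiple of $\phi_\alpha$, gives $|\nabla F_\alpha(s)|\leq C'e^{-d(s)/32}$ whenever $d(s)\geq d_0+4$, with $C'$ independent of $\alpha$. For $\omega=(\frac32,2,\frac32)$ and $t\geq0$ we have $d(t\omega)=t$, and $F_\alpha(t\omega)\to0$ as $t\to\infty$. Integrating along this ray,
\[
|F_\alpha(t\omega)|\leq32\,C'|\omega|\,e^{-t/32}\qquad(t\geq d_0+4).
\]
For a fixed large $t$, this contradicts $\lim_\alpha F_\alpha(t\omega)=1$.
\end{proof}

\section{Von Neumann algebras of lattices}\label{sec:vN}

A tracial von Neumann algebra is \emph{hyperfinite} if it is generated by an increasing net of finite-dimensional unital $*$-subalgebras. This includes $M_k(\C)\otimes L^\infty(X)$ for every probability space $X$.

\begin{thm}\label{thm:embedding}
Let $\Lambda$ be a lattice in $\SL(n,\R)$ or $\PSL(n,\R)$, where $n\geq4$. Let $\Gamma$ be a subgroup of $\SL(3,K)$ for some field $K$, with a trace-preserving action on a hyperfinite tracial von Neumann algebra $N$. Then $L\Lambda$ is not isomorphic to a von Neumann subalgebra, unital or not, of $N\rtimes\Gamma$.
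\end{thm}

\begin{proof}
Put $M=N\rtimes\Gamma$. We claim that $L^4(M)$ has the OAP. Let $\mathbb E_\beta$ be the trace-preserving conditional expectations from $M$ onto an increasing net of finite-dimensional subalgebras generating $N$. For finitely supported $\phi$, the maps
\[
x\longmapsto\sum_g\phi(g)\,\mathbb E_\beta(xu_g^*)\,u_g
\]
have finite rank and cb norm at most $\sum_g|\phi(g)|$ on $L^4(M)$, and they converge pointwise to $m_\phi$. So $m_\phi$ lies in the stable point-norm closure of the finite rank maps. By Theorem~\ref{thm:main}, so does the identity. This proves the claim.

Let $Q\subseteq M$ be a von Neumann subalgebra with unit $q$. The map $x\mapsto\mathbb E_Q(qxq)$ extends to a completely contractive projection of $L^4(M)$ onto $L^4(Q)$, so $L^4(Q)$ has the OAP. Up to complete isometry, $L^4(Q)$ does not depend on the choice of a faithful normal finite trace on $Q$. By Proposition~\ref{prop:four}, $Q$ is not isomorphic to $L\Lambda$.
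\end{proof}

\begin{cor}\label{cor:connes}
Let $n\geq4$.
\begin{enumerate}
\item $L\PSL(n,\Z)$ is not isomorphic to $L\SL(3,\Z)$, nor to any amplification of it.
\item $L^\infty(Y)\rtimes\PSL(n,\Z)$ is not isomorphic to $L^\infty(X)\rtimes\SL(3,\Z)$ for any probability measure preserving actions on $X$ and $Y$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:embedding} with $\Lambda=\PSL(n,\Z)$ and $\Gamma=\SL(3,\Z)$. For (1), every amplification is a corner of $M_k(\C)\rtimes\Gamma$ for some $k$, where the action is trivial. For (2), take $N=L^\infty(X)$ and note that $L\Lambda\subseteq L^\infty(Y)\rtimes\Lambda$.
\end{proof}

\end{document}
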